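\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\A{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\cU{\mathcal{U}}
\def\lra{\longrightarrow}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{How close can an $E_\infty$ ring spectrum come to $BP$?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baker approximated the $p$-local Brown--Peterson spectrum by an $E_\infty$ ring
spectrum with torsion-free homotopy. For odd $p$ we find the optimal range of such
an approximation: it can agree with $BP$ in all degrees below $4(p^3-1)$, and no
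$H_\infty$ ring spectrum agrees with $BP$ through that degree. The obstruction also
shows that neither $BP$ nor $BP\langle3\rangle$ is an $E_{2p+5}$ ring spectrum. At
the prime $2$ we show that $BP$ is neither $E_{11}$ nor $H_\infty$. In the other
direction, $BP$ is an $E_5$ algebra over $MU$ at every prime.
\end{abstract}

\maketitle

\section*{Introduction}

The problem of how commutative the multiplication on $BP$ can be made was posed by
May in the 1970s. Building on \cite{Pr,HKM}, Baker \cite{Ba} constructed a finite
type $E_\infty$ ring spectrum with torsion-free homotopy which receives a rational
equivalence from $BP$, and which would be equivalent to $BP$ if $BP$ were $E_\infty$.

That hypothesis turned out to be false. Lawson \cite{La1} proved that $BP$ is not
$E_{12}$ at $p=2$, and Senger \cite{Se} that it is not $E_{2(p^2+2)}$ at odd primes.
Both use a secondary operation detecting $v_4$, so their results apply to
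$BP\langle k\rangle$ for $k\geq4$. The best positive result is the $E_4$ structure
of Basterra and Mandell \cite{BM2}; see also \cite{Ri}. More recent work such as
\cite{Su} limits the coherence of $p$-typical orientations rather than that of $BP$.
So Baker's theorem leaves the following question.
\begin{itemize}
\item \emph{Through what range of degrees can an $E_\infty$ ring spectrum agree
with $BP$?}
\end{itemize}

We answer this for odd primes, and improve both bounds on the coherence of $BP$.
\begin{itemize}
\item For $p$ odd there is a connective finite type $E_\infty$ ring spectrum $R$
with even, torsion-free homotopy, and a rational equivalence of ring spectra
$BP\lra R$ which is an isomorphism on $\pi_i$ for all $i<4(p^3-1)$
(Theorem~\ref{thm:R}).
\item This is optimal. For $p$ odd, no connective $E_{2p+5}$ or $H_\infty$ ring
spectrum has the Postnikov section of $BP$ through degree $4(p^3-1)$. For $p=2$, no
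connective $E_{11}$ or $H_\infty$ ring spectrum has it through degree $30$
(Theorem~\ref{thm:no}).
\item At every prime, $BP$ is an $E_5$ algebra over $MU_{(p)}$
(Theorem~\ref{thm:E5}).
\end{itemize}
In particular $BP$ is never $H_\infty$, and $BP\langle3\rangle$ is not $E_\infty$ at
any odd prime. The latter settles the odd primary case of a question in
\cite[\S1.2]{Se}. We do not find the largest $n$ for which $BP$ is $E_n$: our results
leave $5\leq n\leq2p+4$ for $p$ odd and $5\leq n\leq10$ for $p=2$. Nor do we
determine the optimal range of degrees at $p=2$.

Our construction starts, as Baker's does, from $S/\!/\alpha_1$. The obstruction at odd
primes is a multiple of $v_3^2$. A $2$-primary class of this shape appears as a
\emph{potential} obstruction in Lawson's calculations \cite{La1,La2} with an
obstruction theory due to Senger, and the complex in Section~\ref{sec:vanish} is
related to theirs. Our obstruction at $p=2$ is a primary form of the one in
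\cite{La1}. The method of computing power operations over a small test ring, and the
operation giving $\phi(w)$ in Section~\ref{sec:formulae}, come from \cite{JN,La1,Se}.
The $E_5$ structure combines the Postnikov method of \cite{BM2} with the idea of Hahn
and Wilson \cite{HW} of working over $MU$ with an odd number of bar constructions.

Everything is $p$-local. We put
\[
q=2(p-1),\qquad d=2(p^3-1)=(p^2+p+1)q,\qquad H=H\F_p .
\]
The dual Steenrod algebra is $\A_*$, and $\cP_*\subset\A_*$ is the image of $H_*BP$.
We write $Q^s$ for Dyer--Lashof operations, $Q_i$ for Milnor primitives, and $\sigma$
for homology suspension.

\section{Attaching $E_\infty$ cells}\label{sec:cells}

In Sections~\ref{sec:cells}--\ref{sec:R} the prime is odd, and \emph{in range} means
in degrees at most $2d-3$. Thus a product of two classes of degree at least $d-1$ is
out of range.

Let $\PP_H(X)$ be the free commutative $H$-algebra on a graded vector space $X$. Its
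homotopy is the free graded commutative algebra on $X\oplus X_1\oplus X_2\oplus\cdots$,
where $X_\ell$ is spanned by the admissible operations of length $\ell$ and
sufficient excess \cite[IX.2]{BMMS}. In particular $X_1$ is spanned by the
$\beta^\epsilon Q^sz$ with $z\in X$ and $2s>|z|$.

Let $C=S/\!/\alpha_1$. Then $H\wedge C$ is free on a class $x$ of degree $q$, and in
range the module of indecomposables of $H_*C$ is $V=\F_px\oplus V_1\oplus V_2$. The
image of $H_*C\lra\A_*$ is $\cP_*$, whose generators in range are the images of $x$,
$Q^px$ and $Q^{p^2}Q^px$ \cite[III.2]{BMMS}.

Let $Z\subset V_1$ be spanned by the classes $\beta^\epsilon Q^sx$ of degree less than
$d-2$, other than $Q^px$. Let $W\subset Z_1$ be the kernel of $Z\oplus Z_1\lra V$.
The only basis elements of $Z_1$ or $V_2$ below degree $d-2$ are the admissible
classes $\beta^\epsilon Q^{p^2-1}\beta Q^px$. Also, in range, $V_2$ is spanned by the
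image of $Z_1$ and by operations on $Q^px$. Hence the following hold in range.
\begin{itemize}
\item $W$ lies in degrees at least $d-2$. Its part in degrees divisible by $q$
consists of combinations of classes $Q^sz$ with $|z|$ even, and lies above degree $d$.
\item The cokernel of $Z\oplus Z_1\lra V$ is the sum of the span of the three
generators above and a space $U'$. The latter lies in degrees at least $d-1$ which
are congruent to $0$ or $-1$ modulo $q$.
\end{itemize}
Subtracting polynomials in $x$ and $Q^px$, we lift $Z$ to the kernel of
$H_*C\lra\A_*$.

\begin{prop}\label{prop:C0}
By attaching $E_\infty$ cells to $C$ we can form $C_0$ with
$H\wedge C_0\simeq(H\wedge C)\wedge_{\PP_H(Z)}H$. In range, the image of
$H_*C_0\lra\A_*$ is $\cP_*$, its kernel $K_0$ is a free $\cP_*$-module, and
\[
U_0:=K_0\otimes_{\cP_*}\F_p\cong U'\oplus\sigma W .
\]
\end{prop}
\begin{proof}
We kill the basis of $Z$ in order of degree. Suppose that $C'$ is the result of
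killing an initial segment $Z'$. The attaching classes come from $H_*C$, so
$H\wedge C'\simeq(H\wedge C)\wedge_{\PP_H(Z')}H$. By the K\"unneth spectral sequence
\cite{EKMM}, below degree $d-2$ the algebra $H_*C'$ is the quotient of $H_*C$ by the
generators in $Z'\oplus Z'_1$. So the next basis element $z$ has least degree in the
kernel of $H_*C'\lra\A_*$, and is therefore primitive. As $|z|\equiv0,-1\pmod q$, the
Adams $E_2$-term of $C'$ vanishes in stem $|z|-1$, because that of $BP$ does. Hence
$z$ is spherical and we can attach the next cell.

Now consider the K\"unneth spectral sequence for $H_*C_0$. A complement of $W$ in
$Z\oplus Z_1$ maps to part of a set of free generators of $H_*C$. By change of rings,
the $E^2$-term is the Koszul homology of $W$ acting on the remaining generators. In
range the Koszul complex is
\[
\cP_*\otimes(\F_p\oplus U'\oplus\sigma W).
\]
So $H_*C_0$ has no classes of degree congruent to $1$ modulo $q$ up to degree $d+1$.
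An element of least degree in the image in $\A_*$ but outside $\cP_*$ would be
primitive in $\A_*/\cP_*$. It would then have degree $2p^j-1$, with $j\leq3$ if it is
in range. Hence the image is $\cP_*$.

The ideal $K_0$ starts in degree $d-1$ or above, so in range it is a $\cP_*$-module.
Regarding $\cP_*$ also as a quotient Hopf algebra of $\A_*$ makes $K_0$ a Hopf module,
so it is free \cite{MM}. The same applies to the intersection of $K_0$ with the image
of $H_*C$. This intersection is the cokernel of the Koszul differential
$\cP_*\otimes\sigma W\lra\cP_*\otimes U'$, whose image is decomposable. So that
differential is zero. Higher Koszul terms begin in degree $2d-2$ with products of
cycles, and filtration $0$ vanishes in degree $2d-3$. Thus the spectral sequence
collapses in range.
\end{proof}

\section{A vanishing result}\label{sec:vanish}

Let $U$ be a graded module over the $Q_i$, acting as in homology, and let $U^*$ be
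the dual of its part in range. Define a cochain complex
\[
\cC(U)=U^*\otimes\F_p[v_0,v_1,\ldots],\qquad\delta=\sum_iv_iQ_i,
\]
in which $u\otimes v^I$ has degree $|u|-|v^I|$. We will show that $H^1\cC(U_0)=0$.

Let $G=\Sigma_p\wr\Sigma_p$. Let $c_1\in H^q(BG)$ be pulled back from the generator
for the outer $\Sigma_p$. Let $c_2\in H^{pq}(BG)$ be the external Steenrod power of
the generator for the inner $\Sigma_p$.

\begin{lem}\label{lem:wreath}
There is a linear map from the ideal $(c_1)\subset H^*(BG)$ to $U_0^*$ which raises
degree by $p^2q+1$ and commutes with the $Q_i$ up to an overall sign. It kills the
classes $c_1^bc_2$. The images of the $c_1^bc_2^a$ with $b\geq2$, $a\geq1$ span $U_0^*$
in degrees congruent to $1$ modulo $q$.
\end{lem}
\begin{proof}
Since $Z$ maps to zero in $H_*C_0$, we have
\[
H\wedge C_0\wedge_CC_0\simeq(H\wedge C_0)\wedge_H\PP_H(\sigma Z).
\]
Let $M$ be the module of indecomposables of $H_*(C_0\wedge_CC_0)$ modulo the image of
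the left factor. In range, $M=\sigma Z\oplus(\sigma Z)_1$. The right factor gives a map
$U_0\lra M$ commuting with the $Q_i$, which lands in $(\sigma Z)_1$ for degree
reasons. By naturality of the K\"unneth spectral sequence, it takes
$\sigma w\in\sigma W$ to the homology suspension of $w\in Z_1$.

The Nishida relations express $Q_i\beta^\epsilon Q^sz$ through operations applied to
$z$ and the $Q_jz$ (compare \cite{La2}). So $(\sigma Z)_1$ is a submodule of $M$ whose
structure is determined by that of $\sigma Z$. The latter is the suspension of the
submodule $Z\subset H_*(D_pS^q)$, where $D_p$ is the extended power. Hence, up to
suspension, $(\sigma Z)_1$ is a subquotient of $H_*(D_pD_pS^q)$. Namely, it is the
span of the $p$-fold products of elements of $Z$ and the classes
$e_j\otimes z^{\otimes p}$, modulo the products and the classes with $j\leq p-1$. The
ideal $(c_1)$ annihilates what is factored out, so the Thom isomorphism gives the
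required map.

Up to a unit, $c_1^bc_2^a$ is dual to $Q^sz$, where $z=Q^{p-1+a}x$ and $2s=|z|+2b$.
Since $Q^px\notin Z$, the classes with $a=1$ map to zero. In degrees congruent to $1$
we have $U_0=\sigma W$, and the relevant elements of $W$ are combinations of these
$Q^sz$. Those with $b=1$ are admissible, so they are independent in $V_2$. Thus every
non-zero element of $W$ in these degrees has a term with $b\geq2$.
\end{proof}

\begin{prop}\label{prop:vanish}
We have $H^1\cC(U_0)=0$.
\end{prop}
\begin{proof}
The cohomology of $G$ is detected on $\Sigma_p^p$ and the diagonal subgroup
$C_p\times C_p$ \cite{Qu2}. So the ideal $(c_1)$ injects into
\[
H^*(BC_p\times BC_p)=\F_p[\alpha,\gamma]\otimes\Lambda(a,a'),
\qquad Q_ia=\alpha^{p^i},\quad Q_ia'=\gamma^{p^i}.
\]
Normalise so that $c_1=\alpha^{p-1}$ and $c_2=(\gamma^p-c_1\gamma)^{p-1}$, and put
\[
e=\alpha\gamma^p-\alpha^p\gamma,\qquad d_0=e^{p-1}=c_1c_2,\qquad d_1=c_2+c_1^p .
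\]
The classes
\[
\zeta=a\alpha^{p-2}c_2,\qquad\eta=e^{p-2}(\alpha a'-a\gamma)
\]
come from $H^*(BG)$. Indeed, up to a unit, $\eta$ is $\alpha^{(p-1)/2}$ times the
external power of the inner generator $a'\gamma^{p-2}$. Using
$\alpha\gamma^{p^2}-\alpha^{p^2}\gamma=ed_1$, for $g\in c_1\F_p[c_1,d_1]$ we get
\[
\delta(g\zeta)=\pm gd_0(v_0+v_1c_1+v_2c_1^{p+1}),\qquad
\delta(g\eta)=\pm gd_0(v_1+v_2d_1)
\]
in $\cC(U_0)$. The terms involving $Q_i$ with $i\geq3$ are out of range.

By Lemma~\ref{lem:wreath}, the degree $1$ part of $\cC(U_0)$ is spanned by multiples
of classes $gd_0$. The two boundaries eliminate $v_0$ and $v_1$. So modulo boundaries
it is spanned by the monomials $v_2^jv_3^\ell c_1^id_1^kd_0$ with $i\geq1$ and
\begin{equation}\label{eq:degree}
j(p+1)+\ell(p^2+p+1)=(p^2+p+1)+i+pk<2(p^2+p+1).
\end{equation}
If $k\leq j$, such a monomial is cohomologous to
$\pm v_1^kv_2^{j-k}v_3^\ell c_1^{i+1}c_2$, which is zero by Lemma~\ref{lem:wreath}. If
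$k>j$, the equation in \eqref{eq:degree} gives
\[
j\geq p+1+(1-\ell)(p^2+p+1).
\]
For both possible values $\ell=0,1$, this contradicts the inequality in
\eqref{eq:degree}.
\end{proof}

\section{Construction of $R$}\label{sec:R}

\begin{prop}\label{prop:trunc}
The spectrum $\tau_{<2d}BP$ admits an $E_\infty$ ring structure.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:C0} and the Adams spectral sequence, $C_0$ has no odd
homotopy below degree $d-1$. Form $C_1$ by attaching even $E_\infty$ cells, of
dimension at least $d$, to kill all the odd homotopy. In range this amounts to
attaching $C_0$-module cells, so $H_*(C_1/C_0)$ is a free $\cP_*$-module on even
classes. As before, the image of $H_*C_1$ in $\A_*$ is $\cP_*$ in range. Define $K_1$
and $U_1$ as for $C_0$.

The long exact sequence of the pair is a sequence of Hopf modules, so it stays exact
after applying $-\otimes_{\cP_*}\F_p$. Hence $U_0\lra U_1$ has kernel $U^-$ in odd
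degrees and cokernel $U^+$ in even degrees. Then $H^0\cC(U^-)=0=H^1\cC(U^+)$, which
gives injections
\[
H^1\cC(U_1)\lra H^1\cC(U_0/U^-)\lra H^1\cC(U_0)=0 .
\]

As $C_1$ is even, there is an $E_2$ map $BP\lra MU\lra C_1$ by \cite{BM2,CM}. Its
cofibre $\cU$ is a $BP$-module with $\pi_*(H\wedge_{BP}\cU)=U_1$ in range. In
particular $\cU$ is $(d-2)$-connected. Since $C_1$ is even and $\pi_{d-2}BP=0$, we get
$\tau_{<d}BP\simeq\tau_{<d}C_1$. Call this $E_\infty$ ring spectrum $B$.

Let $\cU'$ be the $(2d-3)$-skeleton of a minimal $BP$-cell structure on $\cU$. The
Adams spectral sequence for $BP$-module maps from $\cU'$ to suspensions of $BP$ has
$E_2$-term $H^*\cC(U_1)$. So the connecting map $\cU\lra\Sigma BP$ is null on $\cU'$.
Its composite with $\Sigma BP\lra\Sigma\tau_{<2d}BP$ is then null, because the target
has no homotopy above degree $2d-3$. Hence $BP\lra\tau_{<2d}BP$ extends to a
$BP$-module map on $C_1$. This induces a retraction
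\[
r\colon\tau_{[d,2d)}C_1\lra\tau_{[d,2d)}BP .
\]
Modules with homotopy in $[d,2d)$ are the same over $BP$ as over $B$, so $r$ is a map
of $B$-modules. By \cite[\S7.4.1]{Lu}, $\tau_{<2d}C_1$ is a square-zero extension of
$B$ by the source of $r$. Pushing this extension forward along $r$ gives an $E_\infty$
ring spectrum. The map to it from $BP$ is an isomorphism on homotopy below degree $2d$.
\end{proof}

The next observation is valid at all primes.

\begin{lem}\label{lem:atomic}
Let $E$ be a connective ring spectrum with $\tau_{\leq D}E\simeq\tau_{\leq D}BP$ as
spectra, where $D$ is even. Then any map of ring spectra $BP\lra\tau_{\leq D}E$ is an
isomorphism on $\pi_i$ for $i\leq D$.
\end{lem}
\begin{proof}
The map is onto in cohomology, since $H^*BP$ is cyclic. Through degree $D+1$ the two
cohomologies have the same finite dimensions, so it is an isomorphism there.
\end{proof}

\begin{thm}\label{thm:R}
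Let $p$ be odd. There is a connective finite type $E_\infty$ ring spectrum $R$ with
even, torsion-free homotopy, and a map of ring spectra $BP\lra R$ which is a rational
equivalence and an isomorphism on $\pi_i$ for $i<4(p^3-1)$.
\end{thm}
\begin{proof}
Let $T$ be the free rational $E_\infty$ ring spectrum on $v_1,v_2,\ldots$. The ring
spectrum of Proposition~\ref{prop:trunc} has rationalisation $\tau_{<2d}T$. Suppose it
has been extended to a $k$-truncated $E_\infty$ ring spectrum $R_k$, of finite type
and torsion-free, with rationalisation $\tau_{\leq k}T$. The next $k$-invariant of $T$
is a class in the topological Andr\'e--Quillen cohomology of $R_k$ with coefficients
in $\pi_{k+1}T$ \cite{Bas}. As $R_k$ has finite type, it comes from a class with
coefficients in a lattice in $\pi_{k+1}T$. This class defines $R_{k+1}$. Let
$R=\lim_kR_k$.

Since $R$ is even, it has a $p$-typical orientation. By Lemma~\ref{lem:atomic} the
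resulting map $BP\lra R$ is an isomorphism on homotopy below degree $2d$. A change of
$p$-typical coordinate with parameter $t_i\in\pi_{2p^i-2}R$ fixes the image of $v_j$
for $j<i$, and alters that of $v_i$ by $\pm pt_i$ modulo decomposables. So we can
arrange successively that each $v_i$ maps to a generator of $\pi_*T$.
\end{proof}

\section{Power operations for $H_n$ ring spectra}\label{sec:power}

We now allow any prime, and fix the following data.
\[
\begin{array}{c|cccc}
 & m & D & h & k\\ \hline
p>2 & p+2 & 2d & 3 & \F_p[v]/(v^3)\\
p=2 & 5 & 30 & 4 & \F_2[v]/(v^2)
\end{array}
\]
Here $|v|=|v_h|$, and we put $n=2m+1$. From now on $D_j$ is the extended power formed
with the little $n$-cubes operad $\cC_n$. An \emph{$H_n$ ring spectrum} has maps
$D_jE\lra E$ satisfying the usual identities in the homotopy category
\cite[Chapter~I]{BMMS}. Both $E_n$ and $H_\infty$ ring spectra are examples. In the
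connective case the structure passes to Postnikov sections.

Until the end of Section~\ref{sec:obstruction} we suppose, for a contradiction, that
$E\simeq\tau_{\leq D}BP$ is an $H_n$ ring spectrum. Choose a $p$-typical orientation
$y$, and use Lemma~\ref{lem:atomic} to identify $E_*$ with the truncation of $BP_*$.
Let $A=MU\wedge E$. If $x$ is the standard orientation of $MU$, then
\[
A_*=E_*[b_1,b_2,\ldots],\qquad y=g(x)=\sum_{i\geq0}b_ix^{i+1},\qquad b_0=1 .
\]
Through degree $D$ we also have $A_*=MU_*[t_1,t_2,\ldots]$. Write $F_x$ and $F_y$ for
the two formal group laws. Let $\mu\colon A\lra E$ be the ring retraction taking $x$ to
$y$. Let $\epsilon\colon A_*\lra k$ be $\mu$ followed by the map which sends $v_h$ to
$v$ and kills $p$ and the other $v_j$. It is induced by an $MU$-module map $A\lra K$,
where $K=\tau_{\leq D}k(h)$ is a truncation of connective Morava $K$-theory.

Let $L=\cC_n(p)/\Sigma_p$. As $n$ is odd, the homology of $L$ is that of $B\Sigma_p$
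truncated above degree $mq$ \cite[Chapter~III]{CLM}. So the even part of $A^*(L)$ is
\[
A^*[c]/(c^{m+1},c\tau).
\]
Here $c$ is the Euler class of the complex reduced permutation representation, and
$\tau=\sum\tau_jc^j$ is the transfer of $1$ from $\Sigma_{p-1}$. They restrict on $BC_p$
to $\prod_{i=1}^{p-1}[i](\alpha)$ and $[p](\alpha)/\alpha$, and we adjoin $\alpha$ when
convenient. In particular $\tau_j\in(p,v_1)$ for $j\leq p$. Under $\epsilon$ the class
$\tau$ vanishes, and this ring maps to
\[
\mathcal S=k[c]/(c^{m+1}).
\]

The Thom isomorphism for $x$ gives a power operation
$P\colon A^{2j}(X)\lra A^{2pj}(L\times X)$, with
\[
P(x)=N:=\prod_{i=0}^{p-1}\bigl(x+_{F_x}[i](\alpha)\bigr)
\]
as in \cite{Qu1}. Modulo $c^m$ the operation uses only $n-2$ of the coordinates. Hence
modulo $c^m$ it is multiplicative and satisfies
\[
P(a+b)=P(a)+P(b)+\tau\cdot\frac{(a+b)^p-a^p-b^p}{p}.
\]
For classes from $MU$ these formulae hold exactly.

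Let $P_E$ be the operation on $E$ defined using $y$. Then $P(y)=uP_E(y)$, where the
unit $u\in A^0(L)$ compares the two Thom classes. Expanding $P(g(x))$ gives, modulo
$c^m$,
\begin{equation}\label{eq:main}
uP_E(y)=\sum_iP(b_i)N^{i+1}+\tau\Delta,\qquad
\Delta=\frac{g(x)^p-\sum_ib_i^px^{p(i+1)}}{p}.
\end{equation}
Applying $\mu$ gives, again modulo $c^m$,
\begin{equation}\label{eq:PE}
P_E(y)=\sum_ia_iN_y^{i+1},\qquad a_i=\mu P(b_i),\qquad
N_y=\prod_{i=0}^{p-1}g\bigl(x+_{F_x}[i](\alpha)\bigr).
\end{equation}
Expansions in powers of $N$ are unique, since $N$ is congruent to $x^p$ modulo
nilpotent elements and has no constant term. Put $I_j=(p,v_1,\ldots,v_{j-1})$.

\begin{lem}\label{lem:normal}
For $1\leq j<h$ we have $P_E(v_j)\equiv v_{j+1}c$ modulo $(c^2,I_{j+1})$. If $p$ is odd,
$y$ can be chosen so that $a_{p^j-1}\equiv0$ modulo $(c^2,I_{j+1})$ for $j=1,2$.
\end{lem}
\begin{proof}
Work modulo $(c^2,I_{j+1})$. Then $P_E$ is a ring homomorphism, and $P_E(y)$ is a
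homomorphism from $F_y$ to its image $F'$ under $P_E$. This series has linear term $cy$
and is $y^p$ modulo $c$. It commutes with the $p$-series, and comparing coefficients of
$y^{p^{j+1}}$ gives the first claim.

For degree reasons $a_{p^j-1}\equiv\lambda_jv_{j+1}c$ with $\lambda_j\in\F_p$. Define $y'$
by $y=y'+_{F_y}\lambda_jv_jy'^{p^j}$. Then
\[
P_E(y)\equiv P_E(y')+_{F'}\lambda_jv_{j+1}c\,P_E(y')^{p^j},
\]
so passing to $y'$ makes $\lambda_j$ zero. Do this for $j=2$ and then for $j=1$. The
second change is trivial modulo $(c^2,I_3)$.
\end{proof}

We fix such a $y$. We must also control the top coefficient of $P$, where Browder
brackets can interfere. For an $MU$-module $X$, write $H_*X$ for
$\pi_*(H\wedge_{MU}X)$ and form extended powers over $MU$. Suppose that $X$ is
$d$-connected if $p$ is odd, and connected if $p=2$. Then for any module map $X\lra A$,
the composite to $K$ lifts uniquely to $\Sigma^DH$. This gives a natural functional
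\[
\theta\colon H_DX\lra\F_p .
\]

\begin{lem}\label{lem:phi}
Let $\phi\colon A_*\lra\mathcal S$ be the ring homomorphism which multiplies degrees by
$p$ and agrees with $\epsilon P$ on $MU_*$ and on the $t_j$. Then $\phi=\epsilon P$ in
degrees at most $(2p+2)q$.
\end{lem}
\begin{proof}
The two agree modulo $c^m$. In positive degrees, the coefficient of $c^m$ in either
vanishes unless $|f|=(2p+1)q$. No $t_j$ has this degree, so such an $f$ is an element of
$MU_*$ plus a sum $f'=\sum f_i'f_i''$ of products of classes of positive degree. The
addition formula is exact when one summand comes from $MU$, so we may take $f=f'$.

Regard $f$ as an element of the free $E_n$ $MU$-algebra on the letters $f_i',f_i''$. Then
$P(f)$ lies in a summand with bottom degree $p|f|$, on which $\theta$ is defined. The
coefficient in question is, up to a fixed unit, the value of $\theta$ on the top
Dyer--Lashof operation applied to $f$. By Cohen's description of the homology of free
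algebras \cite[Chapter~III]{CLM}, this class differs from the one given by additivity and
the Cartan formula by monomials in iterated brackets. Each monomial has $2p$ letters and
$p-1$ brackets. It is therefore a product of $p+1$ spherical classes of positive degree,
and such products vanish in $k$. The remaining terms give the coefficient of $c^m$ in
$\sum\epsilon P(f_i')\,\epsilon P(f_i'')=\phi(f)$.
\end{proof}

\section{Some formulae}\label{sec:formulae}

Let $t=b_{p-1}\in A_q$, and choose an expansion $P(t)=\sum_{a=0}^mf_ac^a$ with
$f_a\in A_{(p+a)q}$. We will calculate some of the $\phi(f_a)$.

Let $F=\epsilon_*F_x=\epsilon_*F_y$ and $F'=\phi_*F_y$, which are $p$-typical laws over
$\mathcal S$. Since $MU$ is $E_\infty$, the series $N$ is a homomorphism from $F$ to
$\phi_*F_x$. Hence
\[
\Phi(x)=\sum_i\phi(b_i)N^{i+1}
\]
is a homomorphism from $F$ to $F'$. It is therefore a $p$-typical curve:
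\begin{equation}\label{eq:curve}
\Phi(x)={\sum_i}^{F'}e_ix^{p^i},\qquad|e_i|=2p^i-2p,\qquad e_0=c,\quad e_1=1 .
\end{equation}
Write $\Gamma(a,b)=((a+b)^p-a^p-b^p)/p$.

\subsection*{The case $p>2$}

\begin{prop}\label{prop:odd}
We have $\phi(f_1)=0$ and $\phi(f_{p+1})=v^2c^{p+2}$.
\end{prop}
\begin{proof}
We first find $\phi$. In $\mathcal S$ we have $v^3=c^{p+3}=0$ and $c=-\alpha^{p-1}$. By
Lemma~\ref{lem:normal} and degree considerations, $\phi(v_2)=vc$ and $\phi(v_j)=0$ for
$j\neq2$. So
\[
F(a,b)=a+b-v\,\Gamma(a,b)^{p^2},\qquad F'(a,b)=a+b-vc\,\Gamma(a,b)^p .
\]
For $i\in\F_p$ this gives $x+_F[i](\alpha)=x+i\alpha(1-vc^{p+1}x^{p^3-p^2})$, and hence
\[
N=x^p+cx+vc^{p+2}x^{p^3-p^2+1}.
\]
For degree reasons, the only other possible coefficient in \eqref{eq:curve} is
$e_3\in\F_p\cdot vc$. Modulo $c^2$ it equals $\phi(b_{p^2-1})$, so it vanishes by
Lemma~\ref{lem:normal}. Therefore
\[
\Phi(x)=cx+_{F'}x^p=x^p+cx-vc^{p+1}x^{p^3-p^2+p}=N-vc^{p+1}N^{p^2-p+1}.
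\]
Putting $w=b_{p^2-p}$, we conclude that $\phi(w)=-vc^{p+1}$ and that $\phi$ kills all
other $b_i$ with $i>0$. So in degrees at most $(2p+1)q$, the map $\phi$ factors through
the quotient
\[
\bar A=\F_p[w,v_2]/(w^2,v_2^2)
\]
of $A_*$ by $p$, the other generators, $w^2$ and $v_2^2$.

Next we find $P(t)$ in $\bar A[c]/(c^{p+2})\subset\bar A[\alpha]/(\alpha^{p^2})$. Here
$c^m=0$, $\tau=v_2c^{p+1}$, $g(x)=x+wx^{p^2-p+1}$ and $\Delta=wx^{p^2}$. For degree
reasons the only $a_i$ with $i>0$ which could be non-zero is $a_{p-1}\in\F_p\cdot v_2c$,
and it vanishes by Lemma~\ref{lem:normal}. So $P_E(y)=N_y$ by \eqref{eq:PE}.

Modulo the ideal $(w,v_2)$ we have $x+_{F_x}[i](\alpha)=x+i\alpha$, and the $p$-th power
map kills this ideal. Hence
\[
N_y=N\Bigl(1+w\Bigl(\sum_{i\in\F_p}(x+i\alpha)^{p-1}\Bigr)^p\Bigr)=(1+wc^p)N .
\]
Since $\tau\Delta=wv_2c^{p+1}N^p$, equation \eqref{eq:main} becomes
\[
u(1+wc^p)N=\sum_iP(b_i)N^{i+1}+wv_2c^{p+1}N^p .
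\]
Comparing coefficients of $N^p$ gives $P(t)=-wv_2c^{p+1}$. Thus $\phi(f_1)=0$ and
$\phi(f_{p+1})=-\phi(w)\phi(v_2)=v^2c^{p+2}$.
\end{proof}

\subsection*{The case $p=2$}

\begin{prop}\label{prop:two}
We have $\phi(f_3)=vc^5$ and $\phi(f_4)=0$.
\end{prop}
\begin{proof}
Now $v^2=c^6=0$. We have $\phi(v_3)=vc$, and $\phi$ kills the other $v_j$. So
\[
F(a,b)=a+b+va^8b^8,\qquad F'(a,b)=a+b+vca^4b^4,\qquad N=x^2+cx .
\]
The only other possible coefficient in \eqref{eq:curve} is $e_4\in\F_2\cdot vc$, so
\[
\Phi(x)=N+vc^5N^6+e_4N^8 .
\]
Thus $\phi(b_5)=vc^5$, and $\phi$ kills the other generators of $A_*$ of degree at most
$12$. In particular $\phi(f_4)=0$.

To find $f_3$, work in $\F_2[b_5,c]/(b_5^2,c^5)$, killing the other generators. There
$\tau=0$, $u=1$ and
\[
P_E(y)=N_y=N\bigl(1+b_5(x^5+(x+c)^5)\bigr)=N+b_5c^3N^2+b_5cN^3 .
\]
By \eqref{eq:main}, $P(t)=b_5c^3$. Hence $\phi(f_3)=\phi(b_5)$.
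\end{proof}

\section{The obstruction}\label{sec:obstruction}

\begin{thm}\label{thm:no}
Let $(n,D)=(2p+5,\,4(p^3-1))$ if $p$ is odd, and $(n,D)=(11,30)$ if $p=2$. There is no
connective $H_n$ ring spectrum $E$ with $\tau_{\leq D}E\simeq\tau_{\leq D}BP$ as spectra.
\end{thm}
\begin{proof}
We may replace $E$ by $\tau_{\leq D}E$ and use the notation above. Let
\[
X=D_p(\Sigma^qMU),\qquad Y=D_{p^2}(\Sigma^qMU).
\]
The class $t$ induces maps $X\lra A$ and $Y\lra A$. The two composites $D_pX\lra Y\lra A$
and $D_pX\lra D_pA\lra A$ agree. As $n$ is odd, $H_*Y$ injects into the homology of the
corresponding $E_\infty$ extended power \cite[Chapter~III]{CLM}. So the usual Adem
relations hold in it, even for the top operation.

The presentation of $MU^*(L)$ shows that $X$ is the fibre of the map
\[
\partial\colon\bigvee_{a=0}^m\Sigma^{(p+a)q}MU\lra\bigvee_{a=1}^m\Sigma^{(p+a)q}MU,
\qquad\partial\iota_a=\sum_{j<a}\tau_j\iota'_{a-j},
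\]
where $\iota_a$ and $\iota'_a$ are the generators. The map $X\lra A$ factors through the
source of $\partial$ by $\iota_a\mapsto f_a$. In homology, the class of $X$ in degree
$(p+a)q$ maps to a unit multiple of $\iota_a$, and the odd classes map to zero.

\emph{The case $p>2$.} As $Y$ is connected, the map $Y\lra A\lra K$ lifts to
$\tau_{\geq d}K$ and defines a class $\theta'\in H^dY$. We claim that $\theta'=0$.

The group $H_dY$ is spanned by $Q^{p^2}Q^pt$ and by classes coming from $X^{\wedge p}$.
The value of $\theta'$ on the former is a multiple of the coefficient of $vc$ in
$\epsilon P(f_1)$. This is zero by Lemma~\ref{lem:phi} and Proposition~\ref{prop:odd}.
The map $X^{\wedge p}\lra K$ is the image under $\epsilon$ of the $p$-fold external product
of $P(t)$. It is null, because every $f_a$ has degree strictly between $0$ and $d$. This
proves the claim. So $Y\lra K$ lifts to a class $\theta_Y\in H^{2d}Y$.

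Since $\tau_0,\ldots,\tau_p\in(p,v_1)$, the restriction of $\partial$ to $\iota_{p+1}$
factors through
\[
(p,v_1)\colon\Sigma^{(2p+1)q}MU\lra\Sigma^{(2p+1)q}MU\vee\Sigma^{2pq}MU .
\]
Let $X'$ be the fibre of this map. We get a map $X'\lra X$ which takes the top class $z$ to
a unit multiple of $Q^{2p}t$. The composite $X'\lra A$ is the projection to the top cell
followed by $f_{p+1}$.

The bottom cell of $D_pX'$ has dimension $p(2pq-1)>d$. So the lift $\theta$ on $D_pX'$ is
unique, and must be the pullback of $\theta_Y$. Consider the top operation
\[
Q^{2p^2+1}z\in H_{2d}(D_pX').
\]
Up to a unit, the value of $\theta$ on it is the coefficient of $v^2c^{p+2}$ in
$\epsilon P(f_{p+1})$. This is non-zero by Lemma~\ref{lem:phi} and
Proposition~\ref{prop:odd}. On the other hand, its image in $H_*Y$ is a multiple of
\[
Q^{2p^2+1}Q^{2p}t=\sum_{i\geq2p+1}\pm\binom{(p-1)(i-2p)-1}{pi-2p^2-1}Q^{2p^2+2p+1-i}Q^it .
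\]
The coefficient for $i=2p+1$ is $\binom{p-2}{p-1}=0$. For $i\geq2p+2$ the outer operation
vanishes, because $2p^2+2p+1-i<(p-1)(i+1)$. So the image is zero, which is a contradiction.

\emph{The case $p=2$.} Here $\theta$ is defined on $Y$ itself. In $H_{30}Y$ we have the
Adem relation
\[
Q^{20}Q^8t=Q^{18}Q^{10}t+Q^{17}Q^{11}t .
\]
The value of $\theta$ on the left side is the coefficient of $vc^5$ in $\epsilon P(f_3)$.
Its value on $Q^{18}Q^{10}t$ is the coefficient of $vc^3$ in $\epsilon P(f_4)$. Its value
on the last term is zero, since $Q^{11}t$ has odd degree. Lemma~\ref{lem:phi} and
Proposition~\ref{prop:two} now give $1=0$.
\end{proof}

Since $|v_{h+1}|>D$, we obtain the following.

\begin{cor}
For $p$ odd, $BP$ and $BP\langle k\rangle$ with $k\geq3$ admit no $E_{2p+5}$ or
$H_\infty$ structure. For $p=2$, $BP$ and $BP\langle k\rangle$ with $k\geq4$ admit no
$E_{11}$ or $H_\infty$ structure.
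\end{cor}

\section{An $E_5$ structure on $BP$}\label{sec:E5}

Let $p$ be any prime, and let $J$ be the set of $i\geq1$ for which $i+1$ is not a power of
$p$. Then $MU_*$ is polynomial on the images of the $v_j\in BP_*$ and on classes $x_i$ of
degree $2i$ with $i\in J$. We construct a tower of $E_5$ $MU$-algebras $B_k$, starting with
$B_0=H\Z_{(p)}$, such that
\[
\pi_*B_k=\bigl(MU_*/(x_i:i\in J)\bigr)_{\leq2k}.
\]
At stage $k$ we allow ourselves to alter $x_k$ by decomposables.

Suppose that $B_k$ is given. Let $\Pi\subset MU_{2k+2}$ be the $\Z_{(p)}$-span of the
monomials in the $v_j$. Let $T_j$ be the $j$-fold bar construction on $H\wedge_{MU}B_k$, an
augmented $E_{5-j}$ algebra over $H$. The augmentation of $H\wedge B_k$ and the Thom
isomorphism give a map of $E_5$ algebras
\[
T_0=(H\wedge B_k)\wedge_{H\wedge MU}H\lra H\wedge_{H\wedge MU}H\simeq H\wedge SU_+ .
\]
So we have comparison maps $\pi_*T_j\lra H_*(B^jSU)$, which are maps of Hopf algebras for
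$1\leq j\leq3$.

\begin{lem}\label{lem:bar}
For $0\leq j\leq5$, in degrees at most $2k+4+j$ we have
\[
\pi_*T_j=\Lambda_j\oplus\sigma^{j+1}(\Pi/p),
\]
and $\sigma^{j+1}$ is injective on $\Pi/p$. For $j=0,2,4$, $\Lambda_j$ is an exterior
subalgebra on odd classes. For $j=1,3$, it is a polynomial subalgebra on even classes.
The summand $\Lambda_5$ lies in even degrees.
\end{lem}
\begin{proof}
All statements refer to the stated degrees. We show at the same time that, for $j\leq3$,
the comparison map is injective on $\Lambda_j$ and zero on the other summand.

As a module, $B_k=\tau_{\leq2k}M$ with $M=MU/(x_i:i\in J)$. The homotopy of
$H\wedge_{MU}M$ is exterior on the $\sigma x_i$, and these map to independent generators of
$H_*SU$. The homotopy of $H\wedge_{MU}\tau_{>2k}M$ is $\Pi/p$ in degree $2k+2$, and zero in
degree $2k+3$. Finally, $\sigma\Pi$ maps to zero in $H_*SU$, because the $v_j$ have zero
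mod $p$ Hurewicz image. This proves the case $j=0$.

To pass from $j$ to $j+1$ we use the bar spectral sequence, which is multiplicative for
$j\leq3$ \cite{BM1}. In our degrees its $E^2$-term is
\[
\Tor^{\Lambda_j}(\F_p,\F_p)\oplus\sigma^{j+2}(\Pi/p).
\]
Any differential landing there starts in filtration at least $3$, hence in
$\Tor^{\Lambda_j}$. If $j$ is even, all these groups lie in even total degree. If $j$ is
odd, $\Tor^{\Lambda_j}$ is generated in filtration $1$. In both cases there are no
differentials.

For $j$ odd, the suspended generators generate an exterior algebra. Indeed their squares
and graded commutators are even classes in filtration at most $1$, where all classes of
positive degree are odd. It remains to treat $\Lambda_1$ and $\Lambda_3$, and to check the
comparison maps.

For $\Lambda_1$, the divided power algebra on the $\sigma^2x_i$ injects into the associated
graded of $H_*BSU$. So the kernel of the comparison map is $\sigma^2(\Pi/p)$. The image is a
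Hopf subalgebra of a polynomial algebra, hence is polynomial by Borel's theorem \cite{MM}.
Lifting its generators defines $\Lambda_1$. By its Poincar\'e series, it has one generator
$y_i$ in each degree $2i$ with $i$ not a power of $p$.

Each $y_i$ is indecomposable in $H_*BU\supset H_*BSU$. To see this, write $i=p^rs$ with
$p\nmid s$ and $s>1$. The $r$-fold Verschiebung takes a representative of
$\gamma_{p^r}(\sigma^2x_{s-1})$ to $\sigma^2x_{s-1}$. This is a non-zero primitive of degree
$2s$, so it is indecomposable in $H_*BU$. As the Verschiebung preserves decomposables, the
claim follows. In particular $\Lambda_2$ injects into the exterior algebra $H_*(B^2SU)$.

For $\Lambda_3$, the divided power algebra on the $\sigma^2y_i$ now injects into the
associated graded of $H_*(B^3SU)$. The primitives of the image are spanned by the
$\sigma^2y_i$, and
\[
(\sigma^2y_i)^p=\sigma^2Q^{i+1}y_i,
\]
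where for $p=2$ we read $Q^{2i+2}$. By Kochman \cite{Ko}, this operation takes a generator
of $H_{2i}BU$ to an indecomposable element. Since $\sigma^2$ is injective on the
indecomposables of $H_*BSU$, we get $(\sigma^2y_i)^p\neq0$. A non-zero element of least
degree with zero $p$-th power would be primitive. So the image is polynomial in our degrees,
and lifting its generators defines $\Lambda_3$.
\end{proof}

\begin{thm}\label{thm:E5}
At every prime, $BP$ admits the structure of an $E_5$ algebra over $MU$.
\end{thm}
\begin{proof}
Let $T$ be the fivefold bar construction on $H\Z_{(p)}\wedge_{MU}B_k$, so that $T/p=T_5$. By
Lemma~\ref{lem:bar} we have $\pi_{2k+9}T_5=0$, so the finitely generated group $\pi_{2k+8}T$
is free. The map $\sigma^6\colon\Pi\lra\pi_{2k+8}T$ is injective modulo $p$, so it has a
retraction.

The $E_5$ Andr\'e--Quillen cohomology of $B_k$ over $MU$ is the reduced cohomology of $T$,
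shifted by $5$ \cite{BM1}. So the retraction comes from a class of degree $2k+3$ with
coefficients in $\Pi$. This class defines a square-zero extension $B_{k+1}$ of $B_k$ by
$\Sigma^{2k+2}H\Pi$, as in \cite{BM2}. Up to sign, the unit map
$MU_{2k+2}\lra\pi_{2k+2}B_{k+1}=\Pi$ is $\sigma^6$ followed by the retraction. It therefore
restricts to an isomorphism on $\Pi$. If $k+1\in J$, we subtract from $x_{k+1}$ the element
of $\Pi$ with the same image; this element is decomposable. This completes the induction.

The limit $B=\lim_kB_k$ is an $E_5$ $MU$-algebra, and the composite $BP\lra MU\lra B$ is an
isomorphism on homotopy groups.
\end{proof}

The argument stops at $E_5$ because $\Lambda_5$ is built from divided power algebras, and a
further bar construction on these produces classes of both parities. Whether $BP$ is $E_6$
remains open.

\begin{thebibliography}{99}

\bibitem{Ba} A.~Baker, \emph{$BP$: close encounters of the $E_\infty$ kind},
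J. Homotopy Relat. Struct. \textbf{9} (2014); arXiv:1204.4878.

\bibitem{Bas} M.~Basterra, \emph{Andr\'e--Quillen cohomology of commutative $S$-algebras},
J. Pure Appl. Algebra \textbf{144} (1999).

\bibitem{BM1} M.~Basterra and M.~A. Mandell, \emph{Homology and cohomology of $E_n$ ring
spectra}, Algebr. Geom. Topol. \textbf{11} (2011).

\bibitem{BM2} M.~Basterra and M.~A. Mandell, \emph{The multiplication on $BP$},
J. Topol. \textbf{6} (2013).

\bibitem{BMMS} R.~R. Bruner, J.~P. May, J.~E. McClure and M.~Steinberger,
\emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176 (1986).

\bibitem{CM} S.~G. Chadwick and M.~A. Mandell, \emph{$E_n$ genera},
Geom. Topol. \textbf{19} (2015).

\bibitem{CLM} F.~R. Cohen, T.~J. Lada and J.~P. May, \emph{The homology of iterated loop
spaces}, Lecture Notes in Math. 533 (1976).

\bibitem{EKMM} A.~D. Elmendorf, I.~Kriz, M.~A. Mandell and J.~P. May, \emph{Rings, modules,
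and algebras in stable homotopy theory}, Math. Surveys Monogr. 47 (1997).

\bibitem{HW} J.~Hahn and D.~Wilson, \emph{Redshift and multiplication for truncated
Brown--Peterson spectra}, Ann. of Math. \textbf{196} (2022).

\bibitem{HKM} P.~Hu, I.~Kriz and J.~P. May, \emph{Cores of spaces, spectra, and $E_\infty$
ring spectra}, Homology Homotopy Appl. \textbf{3} (2001).

\bibitem{JN} N.~Johnson and J.~Noel, \emph{For complex orientations preserving power
operations, $p$-typicality is atypical}, Topology Appl. \textbf{157} (2010).

\bibitem{Ko} S.~O. Kochman, \emph{Homology of the classical groups over the Dyer--Lashof
algebra}, Trans. Amer. Math. Soc. \textbf{185} (1973).

\bibitem{La1} T.~Lawson, \emph{Secondary power operations and the Brown--Peterson spectrum
at the prime $2$}, Ann. of Math. \textbf{188} (2018).

\bibitem{La2} T.~Lawson, \emph{Calculating obstruction groups for $E_\infty$ ring spectra},
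arXiv:1709.09629.

\bibitem{Lu} J.~Lurie, \emph{Higher Algebra} (2017).

\bibitem{MM} J.~W. Milnor and J.~C. Moore, \emph{On the structure of Hopf algebras},
Ann. of Math. \textbf{81} (1965).

\bibitem{Pr} S.~Priddy, \emph{A cellular construction of $BP$ and other irreducible
spectra}, Math. Z. \textbf{173} (1980).

\bibitem{Qu1} D.~Quillen, \emph{Elementary proofs of some results of cobordism theory using
Steenrod operations}, Adv. Math. \textbf{7} (1971).

\bibitem{Qu2} D.~Quillen, \emph{The Adams conjecture}, Topology \textbf{10} (1971).

\bibitem{Ri} B.~Richter, \emph{A lower bound for coherences on the Brown--Peterson
spectrum}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem{Se} A.~Senger, \emph{The Brown--Peterson spectrum is not $\mathbb E_{2(p^2+2)}$ at
odd primes}, arXiv:1710.09822.

\bibitem{Su} E.~Sukarto, \emph{Highly structured complex orientations are atypically
$p$-typical}, arXiv:2612.10553.

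\end{thebibliography}

\end{document}
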